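\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=.9in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Sp}{{\mathbb{S}^2}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\lot}{lot}

\begin{document}
\title{Scattering for the energy--critical wave equation outside a convex obstacle with Neumann boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The defocusing quintic wave equation is studied in the exterior of a sound--hard obstacle in $\R^3$. Finite energy solutions are known to be global. However, under Neumann conditions the boundary term produced by the classical Morawetz multipliers has no sign, and large data scattering has been known only for radial solutions outside a ball.

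We prove that every finite energy solution scatters outside every smooth compact convex obstacle. No symmetry, smallness or strict convexity is assumed. The proof takes two devices from boundary stabilization theory: a flow multiplier bent so that it has no normal component on the boundary, and a two level argument in which only a weak norm of the solution has to be small. The lower order terms created by the bending are removed by a uniqueness theorem for invariant measures.
\end{abstract}
\noindent{\bf keywords:} energy--critical wave equation, Neumann boundary conditions, exterior domain, scattering, flow multipliers, compactness--uniqueness.

\section{Introduction}
\subsection{The PDE Model and an Overview}

Let $\cO\subset\R^3$ be a compact obstacle with smooth boundary $\Gamma$, let $\Omega=\R^3\setminus\cO$, and let $\nu$ be the unit normal pointing out of $\Omega$. We consider real solutions of
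\begin{equation}\label{nlw}
u_{tt}-\Delta u+u^5=0\ \text{ in }\R\times\Omega,\qquad \partial_\nu u=0\ \text{ on }\R\times\Gamma,\qquad (u,u_t)|_{t=0}=(u_0,u_1),
\end{equation}
with finite conserved energy
\[
E=\int_\Omega\Big(\frac12u_t^2+\frac12|\nabla u|^2+\frac16u^6\Big)dx .
\]
The power five is critical for this energy. The basic question on the long time dynamics is whether every solution \emph{scatters}, that is, approaches a solution of the linear problem as $t\to\pm\infty$.

Without an obstacle, global existence is due to Grillakis \cite{G} and Shatah and Struwe \cite{SS}. Scattering follows from the decay of the potential energy proved by Bahouri and Shatah \cite{BS}, see \cite{BG}. With Dirichlet conditions, Burq, Lebeau and Planchon \cite{BLP} proved global existence, and Blair, Smith and Sogge \cite{BSS} proved scattering outside star--shaped obstacles. The latter result has been extended to illuminated obstacles \cite{AS,La} and, recently, to certain pairs of strictly convex obstacles by Lafontaine and Laurent \cite{LL}.

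For Neumann conditions, global existence was proved by Burq and Planchon \cite{BP}. To our knowledge, the only large data scattering result for \eqref{nlw} is that of Duyckaerts and Lafontaine \cite{DL}, in which \emph{the obstacle is a ball and the solution is radial}. The obstruction is explained in the introductions of \cite{DL,LL}. A multiplier with principal part $h\cdot\nabla u$, in the tradition of Morawetz \cite{M}, produces the boundary term
\begin{equation}\label{bt}
\frac12\int_\Gamma\Big(u_t^2-|\nabla_\Gamma u|^2-\frac13u^6\Big)\,h\cdot\nu\;d\Gamma .
\end{equation}
Here $\nabla_\Gamma$ is the tangential gradient. The bracket has no sign, so a sign condition on $h\cdot\nu$ does not help. For this reason the nonradial problem has remained open even for the ball.

The same tangential derivatives obstruct boundary stabilization when a Neumann part of the boundary carries no damping. In their study of the critical Jordan--Moore--Gibson--Thompson equation, Bongarti and Lasiecka \cite{BL} deal with them by a construction of Lasiecka, Triggiani and Zhang \cite{LTZ}: convexity is used to bend a radial field until $h\cdot\nu=0$ on that part of the boundary. They absorb the resulting lower order terms by compactness--uniqueness. They then control the nonlinearity by interpolating between a small low norm and a large high norm. In this paper we carry that scheme over to large solutions of \eqref{nlw}, and obtain scattering for \emph{all} finite energy data outside \emph{any} smooth convex obstacle.

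\section{Main Results and Discussion}

We write $\|\cdot\|_p$ for the norm of $L^p(\Omega)$, $B_R$ for the open ball of radius $R$ about the origin, and $\Omega_R=\Omega\cap B_R$. The origin is arbitrary, and $R_0$ is any radius with $\cO\subset B_{R_0}$. Constants implicit in $\lesssim$ may depend on $\cO$, $R_0$, $E$ and on parameters shown as subscripts, but never on time. The following hypothesis is in force throughout.

\begin{assumption}\label{geo}
The obstacle $\cO$ is compact and convex, with nonempty interior and $C^\infty$ boundary.
\end{assumption}

The boundary may contain flat pieces. The function $d(x)=\operatorname{dist}(x,\cO)$ is convex and smooth on $\overline\Omega$, with $\nabla d=-\nu$ on $\Gamma$. The map $(y,s)\mapsto y-s\nu(y)$ is a diffeomorphism from $\Gamma\times[0,\infty)$ onto $\overline\Omega$, and in these coordinates $\nabla d\cdot\nabla=\partial_s$.

\subsection{Functional Analytic Setting}\label{setting}

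Let $\dot H^1(\Omega)=\{f\in L^6(\Omega):\nabla f\in L^2(\Omega)\}$, with norm $\|\nabla f\|_2$. Restrictions of functions in $C_c^\infty(\R^3)$ are dense in this space, and the Sobolev and Hardy inequalities give
\[
\|f\|_6+\|(1+|x|)^{-1}f\|_2\lesssim\|\nabla f\|_2 .
\]
The phase space is $\HH=\dot H^1(\Omega)\times L^2(\Omega)$. We put $\Phi=(u,u_t)$ and denote by $S(t)$ the group of isometries of $\HH$ defined by the linear Neumann wave equation. For $R\ge R_0$, the \textbf{local energy} and the \textbf{lower order term} are
\[
E_R[u](t)=\|u(t)\|_{H^1(\Omega_R)}^2+\|u_t(t)\|_{L^2(\Omega_R)}^2,\qquad \lot(f)=\|(1+|x|)^{-2}f\|_2 .
\]
We use three known results.

\begin{itemize}
\item[\bf (A)] \emph{Global wellposedness} (\cite[Theorem 1]{BP} and the remark on exterior domains which follows it). For each $(u_0,u_1)\in\HH$, problem \eqref{nlw} has a unique solution with $\Phi\in C(\R;\HH)$ and $u\in L^5_{\rm loc}(\R;L^{10}(\Omega))$. Its energy is conserved.

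\item[\bf (B)] \emph{Linear estimates.} Let $I$ be an interval, $t_0\in I$, and let $v_{tt}-\Delta v=F$ in $I\times\Omega$ with $\partial_\nu v=0$. Then, uniformly in $I$,
\begin{equation}\label{lin}
\|v\|_{L^4(I;L^{12})}+\Big(\int_IE_R[v]\,dt\Big)^{1/2}\lesssim_R\|(v,v_t)(t_0)\|_\HH+\|F\|_{L^1(I;L^2)} .
\end{equation}
The local in time $L^4L^{12}$ bound is \cite[Theorem 1.1]{BSS}. For $F=0$, both global bounds are proved in \cite[Sections 1--2]{HMSSZ} for Neumann conditions outside a nontrapping obstacle, by the method of \cite{SmS,Bu}. The source is added by Duhamel's formula and Minkowski's inequality. A convex obstacle is nontrapping: with the origin inside it, $x\cdot\dot x$ increases at least at unit rate along every generalized ray of unit speed.

\item[\bf (C)] \emph{A priori bound in the whole space} (\cite{BG}, see also \cite{T}). The solution of $v_{tt}-\Delta v+v^5=0$ on $\R\times\R^3$ with data of energy at most $E'$ satisfies $\|v\|_{L^5(\R;L^{10}(\R^3))}\le C(E')$.
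\end{itemize}

All multiplier identities below are justified as follows. We regard the nonlinearity as a given source in $L^1_{\rm loc}(\R;L^2)$, prove the identity for strong solutions of the linear problem, and pass to the limit in the data and the source. The nonlinear terms are then integrated by parts at fixed time. This is allowed because $u(t)\in\dot H^1\cap L^{10}$, and hence $u(t)^6\in W^{1,1}$, for almost every $t$. For multipliers compactly supported in $\Omega$, a cutoff shows that the local versions of these properties suffice.

\subsection{Main Results}

In the following statements $u$ is the solution given by (A), with arbitrary data in $\HH$. The first result concerns the lowest topology.

\begin{theorem}[\bf Decay of Lower Order Terms]\label{thlot}
Under Assumption \ref{geo},
\[
\lim_{T\to\infty}\frac1T\int_0^T\lot(u(t))\,dt=0 .
\]
\end{theorem}

The bent multiplier and the two level argument lift this to the energy level.

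\begin{theorem}[\bf Local Energy Decay]\label{thloc}
Under Assumption \ref{geo}, for every $R\ge R_0$,
\[
\lim_{T\to\infty}\frac1T\int_0^TE_R[u](t)\,dt=0 .
\]
\end{theorem}

This leads to the main result of the paper.

\begin{theorem}[\bf Scattering]\label{thsc}
Under Assumption \ref{geo}, for every $(u_0,u_1)\in\HH$ the solution of \eqref{nlw} belongs to $L^5(\R;L^{10}(\Omega))\cap L^4(\R;L^{12}(\Omega))$, and $\|u(t)\|_6\to0$ as $t\to\pm\infty$. Moreover, there are unique $\Phi_\pm\in\HH$ such that
\[
\lim_{t\to\pm\infty}\|\Phi(t)-S(t)\Phi_\pm\|_\HH=0 .
\]
\end{theorem}

\subsection{Discussion}

Theorem \ref{thsc} removes both symmetry hypotheses from the defocusing theorem of \cite{DL}. The proof is also different, since it uses neither a profile decomposition in $\Omega$ nor channels of energy. We choose $h$ so that \eqref{bt} vanishes. Compared with \cite{BL}, this choice raises two new difficulties.

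\begin{itemize}
\item[\bf a)] The bending creates a lower order term without a sign, which must be handled for large solutions of a nonlinear equation with no damping. We take weak limits of time translates of $u$ and consider invariant measures on them. We show that a typical limit is independent of time outside every ball containing $\cO$. The tool is a frequency function in the sense of Almgren \cite{Al,GL}, applied to averages. The argument is related to Kato's treatment of the reduced wave equation \cite{K}.

\item[\bf b)] A field tangent to a \emph{closed} surface cannot have a positive definite Jacobian along it, because its surface divergence has integral zero. Our multiplier therefore controls, up to the boundary, only the derivative $\nabla d\cdot\nabla u$. But this derivative satisfies a \emph{Dirichlet} condition, so it can be propagated in $L^2\times H^{-1}$. By interpolation, its smallness makes the potential energy near the obstacle small, although the tangential derivatives may be large. The solution is then almost linear, and \eqref{lin} applies.
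\end{itemize}

The far field estimate of Section \ref{secfar} is a time dependent variant of the $r^p$--weighted estimate of Dafermos and Rodnianski \cite{DR}, written for the inward and outward energies used by Shen \cite{Sh}. The passage from Theorem \ref{thloc} to Theorem \ref{thsc} adapts \cite{BS}; for its Dirichlet version see \cite{La,LL}. Our argument gives no decay rate, and no bound for the space--time norms in terms of $E$ alone. We do not treat nonconvex obstacles.

\section{Potential Energy Far from the Obstacle}\label{secfar}

For $r>R_0$ and $\theta\in\Sp$, set $\varphi(t,r,\theta)=ru(t,r\theta)$. Then
\[
\varphi_{tt}-\varphi_{rr}-r^{-2}\Delta_\theta\varphi+r^{-4}\varphi^5=0 .
\]
Define the following nonnegative functions of $(t,r)$:
\[
\alpha=\int_\Sp\frac{(\varphi_t+\varphi_r)^2}{4},\quad
\beta=\int_\Sp\frac{(\varphi_t-\varphi_r)^2}{4},\quad
q_1=\int_\Sp\frac{|\nabla_\theta\varphi|^2}{4r^2},\quad
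q_2=\int_\Sp\frac{\varphi^6}{12r^4}.
\]
Put $q=q_1+q_2$ and $e=\alpha+\beta+2q$. The multipliers $\frac12(\varphi_t\pm\varphi_r)$ give, in the sense of distributions,
\begin{align}
(\partial_t-\partial_r)\alpha+(\partial_t+\partial_r)q&=-(2q_1+4q_2)/r,\label{in}\\
(\partial_t+\partial_r)\beta+(\partial_t-\partial_r)q&=(2q_1+4q_2)/r.\label{out}
\end{align}
All these densities belong to $C(\R;L^1(R_0,\infty))$, so the identities may be tested against bounded Lipschitz weights vanishing at $r=R_0$. Since $\varphi_r^2=r^2u_r^2+(ru^2)_r$, we have for $R\ge R_0$
\begin{equation}\label{en}
\int_R^\infty e\,dr=\int_{|x|>R}\Big(\frac12u_t^2+\frac12|\nabla u|^2+\frac16u^6\Big)dx-\frac R2\int_\Sp u(t,R\theta)^2d\theta\le E .
\end{equation}
Fix a smooth $\zeta(r)$ with $0\le\zeta\le1$, $\zeta=0$ for $r\le R_0$ and $\zeta=1$ for $r\ge2R_0$.

\begin{proposition}\label{far}
For $\rho\ge2R_0$ we have $\displaystyle\limsup_{t\to\infty}\int_{|x|>\rho}u(t,x)^6dx\lesssim\rho^{-1/2}$.
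\end{proposition}

\begin{proof}
Fix $T>0$. For $0\le t\le T$ let
\[
\lambda(t)=\rho+\frac{T-t}3,\qquad f(t,r)=\zeta(r)\min\{r/\lambda(t),1\}^{3/2}.
\]
By \eqref{in},
\[
\frac d{dt}\int f(\alpha+q)\,dr=\int\Big[(f_t-f_r)\alpha+(f_t+f_r)q-\frac fr(2q_1+4q_2)\Big]dr .
\]
For $r>\lambda$ we have $f=1$, and the bracket is nonpositive. For $2R_0<r<\lambda$ we have $f_r=\frac{3f}{2r}$ and $0\le f_t=\frac f{2\lambda}\le\frac f{2r}$, so it is again nonpositive. For $r<2R_0$ it is $O(\lambda^{-3/2}e)$. Since $\int_0^T\lambda^{-3/2}dt\le6\rho^{-1/2}$, we obtain
\[
\frac1{12}\int_{|x|>\rho}u(T,x)^6dx\le\int f(0,r)\,e(0,r)\,dr+C\rho^{-1/2}.
\]
The integral on the right tends to zero as $T\to\infty$, by dominated convergence.
\end{proof}

\section{Compactness--Uniqueness -- Proof of Theorem \ref{thlot}}\label{seccu}

\subsection{Compactness -- Weak limits of time translates}

Let $\mathcal B$ be a closed ball of $\HH$ containing the trajectory of $\Phi$, with the weak topology. It is compact and metrizable, and its topology is generated by pairings with functions in $C_c^\infty(\Omega)$. By the equation, such pairings of $u(t)$ and $u_t(t)$ are Lipschitz on $\R$. Hence the translates $\Phi(\cdot+s)$ are relatively compact in $C(\R;\mathcal B)$, for locally uniform convergence.

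Let $\cX$ be the set of their limit points as $s\to+\infty$. It is a compact metric space on which time translations act as a continuous flow. Its elements have the form $(U,U_t)$, and we denote them by $U$.

\begin{lemma}
Every $U\in\cX$ satisfies
\begin{equation}\label{weak}
\int_\R\int_\Omega\big(-U_t\psi_t+\nabla U\cdot\nabla\psi+U^5\psi\big)\,dx\,dt=0,\qquad\psi\in C_c^\infty(\R\times\R^3).
\end{equation}
Moreover, uniformly in $U\in\cX$ and $t\in\R$,
\begin{align}
\|U(t)\|_{L^6(|x|>\rho)}&\lesssim\rho^{-1/12}&&\text{if }\rho\ge2R_0,\label{tail}\\
\|U\|_{L^5(t,t+\delta;L^{10}(B(x_0,\delta)))}&\lesssim1&&\text{if }B(x_0,3\delta)\subset\Omega.\label{str}
\end{align}
\end{lemma}

\begin{proof}
Weak convergence in $\dot H^1(\Omega)$ implies strong convergence in each $L^5(\Omega_R)$. So \eqref{weak} follows from the same identity for $u$. Proposition \ref{far} and lower semicontinuity give \eqref{tail}.

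It is enough to prove \eqref{str} for $u$ itself. Multiply $\Phi(t)$ by a cutoff which equals one on $B(x_0,2\delta)$, is supported in $B(x_0,3\delta)$, and has gradient $O(\delta^{-1})$. By H\"older's inequality, the resulting data on $\R^3$ have energy $\lesssim1$. By finite speed of propagation, the corresponding solution agrees with $u$ on $(t,t+\delta)\times B(x_0,\delta)$. Now apply (C).
\end{proof}

\subsection{Uniqueness -- Averaged multiplier identities}

Let $\mu$ be an ergodic invariant Borel probability measure on $\cX$. Write $\EE$ for integration with respect to $\mu$, and put
\[
a=\EE\,U(0)\in\dot H^1(\Omega).
\]

\begin{proposition}[\bf Uniqueness]\label{uniq}
Let $B$ be an open ball containing $\cO$. Then, for $\mu$--almost every $U$, we have $U(0)=a$ outside $B$.
\end{proposition}

The proof occupies this subsection and the next. We place the origin so that $B=B_{R_0}$. Constants may now depend on $\mu$. We begin with the mean $a$, and write $\Lambda a=a+2x\cdot\nabla a$.

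\begin{lemma}
We have $\Delta a=\EE\,U(0)^5$ and $a\in H^2_{\rm loc}(\Omega)$. For large $\rho$,
\begin{equation}\label{mean}
\|a\|_{L^6(|x|>\rho)}\lesssim\rho^{-1/12},\qquad\|\Lambda a\|_{L^6(\rho<|x|<2\rho)}\lesssim1,\qquad\sup_{|x|=\rho}a^4\lesssim\rho^{-2-1/6}.
\end{equation}
\end{lemma}

\begin{proof}
By invariance, $\EE\,U(t)$ and $\EE\,U(t)^5$ do not depend on $t$. Averaging \eqref{weak} gives $\Delta a=\EE\,U(0)^5=\delta^{-1}\EE\int_0^\delta U^5dt$. By \eqref{str}, it follows that
\[
\|\Delta a\|_{L^2(B(x_0,\delta))}\lesssim\delta^{-1}\qquad\text{if }B(x_0,3\delta)\subset\Omega .
\]
Thus $a\in H^2_{\rm loc}(\Omega)$. By interior elliptic estimates, the functions $a_\rho=\rho^{1/2}a(\rho\,\cdot)$, for large $\rho$, are bounded in $H^2\subset W^{1,6}$ on $\{1<|x|<2\}$. This is the second bound in \eqref{mean}. The first follows from \eqref{tail}. The third follows from the interpolation inequality
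$\|a_\rho\|_{L^\infty}\lesssim\|a_\rho\|_{L^6}^{1/2}\|a_\rho\|_{W^{1,6}}^{1/2}\lesssim\rho^{-1/24}$ on the same annulus.
\end{proof}

Set $w=U-a$, so that $\EE\,w(t)=0$, and define
\[
g=U^5-a^5,\qquad G=\frac{U^6-a^6}6-a^5w,\qquad J=g-5a^4w .
\]
Direct calculation gives
\begin{equation}\label{alg}
G_r=gw_r+Ja_r,\qquad wg+aJ=6G,\qquad |J|\lesssim(|U|^3+|a|^3)w^2,
\end{equation}
and $g=Qw$ with $0\le Q\lesssim U^4+a^4$. By Young's inequality,
\begin{equation}\label{alg2}
wg-2G=w^2\Big(\frac{10}3a^3w+5a^2w^2+3aw^3+\frac23w^4\Big)\ge-Ca^4w^2 .
\end{equation}
For $r>R_0$, the function $v=rw$ solves
\begin{equation}\label{veq}
v_{tt}-v_{rr}-r^{-2}\Delta_\theta v+rg=r\,\EE g .
\end{equation}
The right side depends neither on $t$ nor on $U$. We use the notation $\av{F}(r)=\EE\int_\Sp F(0,r,\theta)\,d\theta$, and introduce
\begin{align*}
H(r)&=\av{v^2},& D(r)&=\int_r^\infty\av{v_r^2+s^{-2}|\nabla_\theta v|^2+s^2wg}ds,\\
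K(r)&=\int_r^\infty\av{v_t^2}ds,& Z(r)&=\int_r^\infty\av{s^2J\Lambda a}ds .
\end{align*}
The functions $H,D,K$ are nonnegative and finite. By Hardy's inequality, $r^{-2}H\in L^1(R_0,\infty)$. Also, $H$ is locally absolutely continuous, with $H'=2\av{vv_r}$ almost everywhere.

The Sobolev inequality outside a ball has a constant independent of the radius. Together with $v_r^2=r^2w_r^2+(rw^2)_r$, it gives
\[
\EE\|w(0)\|_{L^6(|x|>r)}^2\lesssim\EE\|\nabla w(0)\|^2_{L^2(|x|>r)}\le D(r)+H(r)/r .
\]
Therefore, by \eqref{alg} and H\"older's inequality, for any shell $\Sigma\subset\{|x|>r\}$,
\begin{equation}\label{shell}
\EE\int_\Sigma|J\Lambda a|\,dx\lesssim\|\Lambda a\|_{L^6(\Sigma)}\,\sup_{U\in\cX}\|U(0)\|^3_{L^6(\Sigma)}\,\Big(D(r)+\frac{H(r)}r\Big).
\end{equation}
Sum over dyadic shells, using \eqref{tail} and \eqref{mean}. This shows that the integral defining $Z$ converges absolutely, and that
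\begin{equation}\label{Zfar}
|Z(r)|\lesssim r^{-1/4}\big(D(r)+H(r)/r\big)\qquad\text{for large }r .
\end{equation}

\begin{lemma}[\bf Averaged Identities]
The function $H'$ is locally absolutely continuous on $(R_0,\infty)$, and
\begin{align}
-\tfrac12H'&=D-K,\label{id1}\\
\tfrac12(rH')'&=2r\av{v_r^2}+r^3\av{wg-2G}+2K-Z.\label{id2}
\end{align}
\end{lemma}

\begin{proof}
Let $\psi\in C_c^\infty(R_0,\infty)$. Multiply \eqref{veq} by $\psi v$ and by $-2\psi v_r$, integrate over $0<t<1$, $r$ and $\theta$, and apply $\EE$. By \eqref{str} and $a\in H^2_{\rm loc}$, this is justified as in Section \ref{setting}, with bounds uniform in $U$. The terms at $t=0$ and $t=1$ cancel because $\mu$ is invariant. The right side of \eqref{veq} contributes nothing because $\EE v=\EE v_r=0$.

The first multiplier gives, in distributions,
\begin{equation}\label{H2}
\tfrac12H''=\av{v_r^2-v_t^2+r^{-2}|\nabla_\theta v|^2+r^2wg}.
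\end{equation}
The right side is integrable, so $H'$ has a limit at infinity. The limit is zero, since $|H'|/r\le\av{v_r^2}+r^{-2}H$ is integrable. This proves \eqref{id1}.

For the second multiplier, put
\[
P=\av{v_r^2+v_t^2-r^{-2}|\nabla_\theta v|^2-2r^2G}\in L^1(R_0,\infty).
\]
By \eqref{alg}, $rgv_r=rwg+r^2(G_r-Ja_r)$. Hence
\[
P'=\av{2r^{-3}|\nabla_\theta v|^2+2r(wg-2G)-2r^2Ja_r}.
\]
Combining this with \eqref{H2} and $wg-6G=-aJ$, we find
\[
\big(rP-\tfrac12H'\big)'=\av{2v_t^2+r^2(wg-6G)-2r^3Ja_r}=\av{2v_t^2-r^2J\Lambda a}.
\]
So $rP-\frac12H'$ has a limit at infinity. It is zero, because $P$ is integrable and $H'\to0$. Therefore $rP=\frac12H'-2K+Z$. On the other hand, \eqref{H2} gives $\frac12H''+P=\av{2v_r^2+r^2(wg-2G)}$. Eliminating $P$ yields \eqref{id2}.
\end{proof}

\subsection{The frequency function -- Proof of Proposition \ref{uniq}}

We must show that $H\equiv0$. Suppose throughout this subsection that $H\not\equiv0$. We first prove that $H$ then behaves like a power of $r$.

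\begin{lemma}[\bf Key Lemma]\label{freq}
For large $r$ we have $H(r)>0$. There is $\gamma\in[0,\infty)$ such that
\begin{equation}\label{limD}
\liminf_{r\to\infty}\frac{rD(r)}{H(r)}=\gamma
\end{equation}
and, for large $r$,
\begin{equation}\label{power}
H(r)\gtrsim r^{-2\gamma-1/12},\qquad D(r)\lesssim r^{-2\gamma-1+1/12}.
\end{equation}
\end{lemma}

\begin{proof}
Let $R_1=\sup\{r:H(r)>0\}\in(R_0,\infty]$. For $r$ near $R_1$ we have
\[
|Z|\le\eta\,(D+H/r),\qquad\text{where }\eta(r)\to0\text{ as }r\uparrow R_1 .
\]
Indeed, if $R_1=\infty$ we take $\eta=Cr^{-1/4}$, by \eqref{Zfar}. If $R_1<\infty$, then $J=0$ for $|x|>R_1$ almost surely, and by \eqref{shell} we may take $\eta=C\|\Lambda a\|_{L^6(r<|x|<R_1)}$.

Choose $r_1$ near $R_1$ with $H(r_1)>0$ and $\eta\le1$ on $[r_1,R_1)$. Let $[r_1,r_2)$ be the maximal interval starting at $r_1$ on which $H>0$; then $r_2\le R_1$. On this interval define the frequency
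\[
N=-\frac{rH'}{2H}.
\]
By \eqref{id1}, $D=K+NH/r$. Use \eqref{id2}, \eqref{alg2} and the inequality $(H')^2\le4H\av{v_r^2}$. They give
\[
N'=-\frac{(rH')'}{2H}+\frac{r(H')^2}{2H^2}\le Cr\sup_{|x|=r}a^4-\frac{2K}H+\eta\Big(\frac KH+\frac{N+1}r\Big).
\]
Hence
\begin{equation}\label{Nineq}
N'+\frac KH\le b\,(1+|N|),\qquad b(r)=\frac{\eta(r)}r+Cr\sup_{|x|=r}a^4 .
\end{equation}
By \eqref{mean}, $b\in L^1(r_1,R_1)$ in both cases. By \eqref{Nineq}, the function
\[
r\mapsto\int_0^{N(r)}\frac{d\sigma}{1+|\sigma|}-\int_{r_1}^rb\,ds
\]
is nonincreasing. So $N$ is bounded above and has a limit $\gamma\in[-\infty,\infty)$ as $r\uparrow r_2$. Since $(\log H)'=-2N/r$, the function $H$ cannot vanish at a finite $r_2$. Thus $r_2=R_1=\infty$.

If $\gamma=-\infty$, then $H\gtrsim r^2$ for large $r$, contrary to $r^{-2}H\in L^1$. So $\gamma$ is finite, and \eqref{Nineq} gives $\int_{r_1}^\infty K/H\,dr<\infty$. In particular, $\liminf rK/H=0$. As $rD/H=N+rK/H$, this proves \eqref{limD} and shows that $\gamma\ge0$.

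Finally, $N\to\gamma$ implies $r^{-2\gamma-1/12}\lesssim H\lesssim r^{-2\gamma+1/12}$. Since $K$ is nonincreasing,
\[
\frac r2K(r)\le\int_{r/2}^rK\,ds\lesssim\sup_{[r/2,r]}H .
\]
The bound for $D=K+NH/r$ follows.
\end{proof}

The behavior in Lemma \ref{freq} is that of a static harmonic function of degree $\gamma$. Ergodicity prevents $w$ from having a static part, and the next lemma exploits this.

\begin{lemma}\label{modes}
Let $Y_l$ be a real normalized spherical harmonic of degree $l\le\gamma$, and let $y(r)=\int_\Sp v(0,r,\theta)Y_l(\theta)\,d\theta$. Then $\EE\,y(r)^2=o(H(r))$ as $r\to\infty$.
\end{lemma}

\begin{proof}
In this proof $\|\cdot\|$ is the norm of the complex space $L^2(\mu)$, and $r$ is large. Time translations act on $L^2(\mu)$ as a strongly continuous unitary group $e^{itA}$, with $A$ self--adjoint. By ergodicity, $\ker A$ consists of the constants. Since $\EE\,y(r)=0$, we have $y(r)\perp\ker A$.

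\emph{Step 1: the source.} Let $f(r)=r\int_\Sp(g-\EE g)(0,r,\theta)Y_l(\theta)\,d\theta$. Integration along rays and \eqref{tail} give
\[
\int_\Sp U(0,r\theta)^4d\theta\le4r^{-2}\|U(0)\|^3_{L^6(|x|>r)}\|\nabla U(0)\|_2\lesssim r^{-9/4},
\]
and the same bound holds for $a$. Since $|g|=Q^{1/2}(wg)^{1/2}$, the Cauchy--Schwarz inequality on $\Sp$ yields $\|f(r)\|^2\lesssim r^{-9/4}\av{r^2wg}$. By \eqref{power},
\[
\int_\rho^{2\rho}\|f\|\,dr\lesssim\rho^{-5/8}D(\rho)^{1/2}\lesssim\rho^{-\gamma-1-1/12}.
\]
As $l\le\gamma$, dyadic summation gives
\begin{equation}\label{fbound}
\int_r^\infty s^{l+1}\|f(s)\|\,ds\lesssim r^{l-\gamma-1/12}.
\end{equation}

\emph{Step 2: decay away from time frequency zero.} Let $\Pi$ be the spectral projection of $A$ on $\{\delta\le|\omega|\le\delta^{-1}\}$, and put $y_\delta=\Pi y$. The $Y_l$--coefficient of $v(t)$ is $e^{itA}y$. Thus \eqref{veq} implies
\begin{equation}\label{ode}
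y_\delta''+A^2y_\delta-\frac{l(l+1)}{r^2}y_\delta=\Pi f .
\end{equation}
This is an ordinary differential equation in the range of $\Pi$, where $A$ is bounded and invertible. Let $p=(\|y_\delta'\|^2+\|Ay_\delta\|^2)^{1/2}$. Then $p^2\le\av{v_r^2+v_t^2}$ is integrable, so $\liminf_{r\to\infty}p=0$. By \eqref{ode}, $|p'|\le C_\delta r^{-2}p+\|f\|$. Gronwall's inequality, applied from infinity, gives $p(r)\le C_\delta\int_r^\infty\|f\|\,ds$. In view of \eqref{fbound}, the function $\xi=r^ly_\delta$ therefore satisfies
\[
\|\xi\|+\|\xi'\|+\|A\xi\|\to0\qquad\text{as }r\to\infty .
\]

\emph{Step 3: a bound independent of $\delta$.} Equation \eqref{ode} becomes
\[
\xi''-\frac{2l}r\xi'+A^2\xi=r^l\,\Pi f .
\]
For $\tilde p=(\|\xi'\|^2+\|A\xi\|^2)^{1/2}$ this gives
\[
(\tilde p^{\,2})'=\frac{4l}r\|\xi'\|^2+2r^l\operatorname{Re}(\Pi f,\xi')\ge-2r^l\|f\|\,\tilde p .
\]
By Step 2 we may integrate from infinity, and obtain $\|\xi'(r)\|\le\tilde p(r)\le\int_r^\infty s^l\|f\|\,ds$. A second integration gives $\|\xi(r)\|\le\int_r^\infty s^{l+1}\|f\|\,ds$. So $\|y_\delta(r)\|\lesssim r^{-\gamma-1/12}$, uniformly in $\delta$. Since $y(r)\perp\ker A$, we have $y_\delta(r)\to y(r)$ as $\delta\to0$. Hence $\|y(r)\|^2\lesssim r^{-2\gamma-1/6}$, which is $o(H(r))$ by \eqref{power}.
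\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{uniq}]
Let $m$ be the least integer larger than $\gamma$. Expand $v(0)$ in spherical harmonics. For a coefficient $y$ of degree $l\ge m$, integration by parts gives
\[
\int_r^\infty\Big(y'^2+\frac{l(l+1)}{s^2}y^2\Big)ds\ge\int_r^\infty\Big(y'+\frac msy\Big)^2ds+\frac mry(r)^2\ge\frac mry(r)^2 .
\]
There is no contribution from infinity, because $y/s\in L^2$. Sum over these coefficients and apply $\EE$. By Lemma \ref{modes}, the finitely many remaining coefficients contribute $o(H)$ to $H$. Since $wg\ge0$, we conclude that $rD\ge(m-o(1))H$. This contradicts \eqref{limD}. Hence $H\equiv0$.
\end{proof}

\subsection{Proof of Theorem \ref{thlot}}

By Rellich's theorem and Hardy's inequality, $\lot$ is weakly continuous on bounded subsets of $\dot H^1(\Omega)$. Suppose that the averages in Theorem \ref{thlot} stay above some $c>0$ along a sequence $T_n\to\infty$. By the Krylov--Bogoliubov argument, a subsequence of the measures $T_n^{-1}\int_0^{T_n}\delta_{\Phi(\cdot+s)}\,ds$ converges to an invariant probability measure on $\cX$, and for this measure $\EE\lot(U(0))\ge c$. By ergodic decomposition, there is an ergodic $\mu$ with $\EE\lot(U(0))>0$.

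Since $\cO$ is convex, each point of $\Omega$ lies outside the closure of some open ball containing $\cO$. Countably many such exteriors cover $\Omega$. By Proposition \ref{uniq}, $U(0)=a$ in $\Omega$ almost surely. By invariance and weak continuity, almost every $U$ equals $a$ at all times. Then \eqref{weak} gives $\int_\Omega(\nabla a\cdot\nabla\psi+a^5\psi)\,dx=0$ for all $\psi\in C_c^\infty(\R^3)$. By density we may take $\psi=a$, so $a=0$. This contradicts $\EE\lot(U(0))>0$. \qed

\section{Local Energy Decay -- Proof of Theorem \ref{thloc}}

\subsection{Control of the normal derivative -- Bent flow multipliers}

We bend the radial Morawetz field so that it vanishes on $\Gamma$, keeping its Jacobian $Dh$ nonnegative.

\begin{lemma}\label{field}
For each $R\ge R_0$ there is a smooth vector field $h$ on $\overline\Omega$ with symmetric Jacobian such that
\begin{itemize}
\item[\bf (i)] $h=0$ on $\Gamma$, and $h=2x/|x|$ for large $|x|$;
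\item[\bf (ii)] $Dh\ge0$ in $\Omega$, and $Dh\ge c_R\nabla d\otimes\nabla d$ in $\Omega_R$ for some $c_R>0$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Theta$ be a smooth convex function with $\Theta(s)=0$ for $s\le-1$ and $\Theta(s)=s$ for $s\ge1$. Then $0\le\Theta'\le1$. Put
\[
\chi_0=\sqrt{1+d^2},\qquad\chi_1=2|x|-2R,\qquad\chi=\chi_1+\Theta(\chi_0-\chi_1),\qquad h=\nabla\chi .
\]
We have $\chi=\chi_0$ in $\Omega_R$ and $\chi=\chi_1$ for large $|x|$. This gives smoothness and (i). Both $\chi_0$ and $\chi_1$ are convex, so
\[
Dh=(1-\Theta')\nabla^2\chi_1+\Theta'\nabla^2\chi_0+\Theta''\,\nabla(\chi_0-\chi_1)\otimes\nabla(\chi_0-\chi_1)\ge0 .
\]
Finally, $\nabla^2d\ge0$ implies $\nabla^2\chi_0\ge(1+d^2)^{-3/2}\nabla d\otimes\nabla d$.
\end{proof}

\begin{proposition}\label{mor}
For $R\ge R_0$ and $T>0$,
\[
\int_0^T\!\!\int_{\Omega_R}|\nabla d\cdot\nabla u|^2dx\,dt\lesssim_R1+\int_0^T\lot(u(t))\,dt .
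\]
\end{proposition}

\begin{proof}
Multiply \eqref{nlw} by $M_hu=h\cdot\nabla u+\frac12u\dv h$. The boundary terms are \eqref{bt} and $\int_\Gamma\partial_\nu u\,M_hu\,d\Gamma$, and both vanish. Thus
\begin{equation}\label{mult}
-\frac d{dt}\int_\Omega u_tM_hu\,dx=\int_\Omega\Big(Dh\,\nabla u\cdot\nabla u+\frac13u^6\dv h+\frac12u\nabla u\cdot\nabla\dv h\Big)dx .
\end{equation}
By Lemma \ref{field}, $h$ is bounded, $0\le\dv h\lesssim_R(1+|x|)^{-1}$ and $|\nabla\dv h|\lesssim_R(1+|x|)^{-2}$. So $\int_\Omega u_tM_hu\,dx$ is bounded, by Hardy's inequality, and the last term contributes $O_R(\lot(u))$. Integrate in time and use Lemma \ref{field}(ii).
\end{proof}

\begin{remark}
If $\cO$ is the closed unit ball, one can take $h=(1-r^{-2})x/r$. Then $\dv h=2/r$, and the last term in \eqref{mult} integrates to $\frac12\int_\Gamma u^2d\Gamma$. This gives, without any symmetry of the data, the Morawetz estimate
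\[
\int_\R\int_\Omega\Big(\frac{u_r^2}{r^3}+\frac{r^2-1}{r^5}|\nabla_\theta u|^2+\frac{u^6}r\Big)dx\,dt+\int_\R\int_\Gamma u^2\,d\Gamma\,dt\le CE .
\]
It implies Theorem \ref{thlot} by H\"older's inequality, so Section \ref{seccu} is not needed for the ball.
\end{remark}

\subsection{Two level estimates}

We first recall the standard consequence of small potential energy, as in \cite{BG,BSS}.

\begin{lemma}\label{small}
There is $\varepsilon_0>0$, depending only on $\cO$ and $E$, with the following property. If $\|u(t)\|_6\le\varepsilon_0$ on an interval $I$, then, uniformly in $I$,
\[
\|u\|_{L^4(I;L^{12})}+\|u^5\|_{L^1(I;L^2)}\lesssim1,\qquad\int_IE_R[u]\,dt\lesssim_R1 .
\]
\end{lemma}

\begin{proof}
We have $\|u^5\|_2\le\|u\|_6\|u\|_{12}^4$. On a compact subinterval, $X=\|u\|_{L^4L^{12}}$ is finite by (A) and \eqref{lin}, and $X\le C\sqrt E+C\varepsilon_0X^4$. For small $\varepsilon_0$, a continuity argument gives $X\le2C\sqrt E$. This bounds $u^5$ in $L^1L^2$, and \eqref{lin} gives the last estimate.
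\end{proof}

By Proposition \ref{far}, we can fix $\rho\ge2R_0$ and $t_*>0$ such that
\begin{equation}\label{outer}
\|u(t)\|_{L^6(|x|>\rho)}\le\varepsilon_0/4,\qquad t\ge t_* .
\end{equation}
In the rest of this section constants may depend on $\rho$. Take $\kappa\in C_c^\infty(B_{3\rho})$ equal to one on $B_{2\rho}$, and set
\[
Y=\kappa\nabla d\cdot\nabla,\qquad z=Yu .
\]
Let $\mathcal L=1-\Delta$ with Dirichlet conditions. We equip $H^{-1}(\Omega)=(H_0^1(\Omega))'$ with the norm $\|f\|_{-1}=\|\mathcal L^{-1/2}f\|_2$. The \textbf{lower level} of the solution is measured by the continuous function
\[
n(t)=\big(\|z(t)\|_2^2+\|z_t(t)\|_{-1}^2\big)^{1/2}+\|u(t)\|_{L^2(\Omega_{2\rho})} .
\]

\begin{proposition}[\bf Two Level Estimates]\label{two}
The following assertions hold.
\begin{itemize}
\item[\bf (i)] $\|u(t)\|_{L^6(\Omega_\rho)}\lesssim n(t)^{1/3}$.
\item[\bf (ii)] For $t_1\le t_2$, \ $n(t_2)\le\big(n(t_1)+C(t_2-t_1)\big)\exp\big(C\|u\|^4_{L^4(t_1,t_2;L^{12})}\big)$.
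\item[\bf (iii)] $\int_0^Tn(t)^2dt=o(T)$ as $T\to\infty$.
\end{itemize}
\end{proposition}

\begin{proof}
{\bf (i)} Rescaling each variable separately in the Sobolev inequality gives
\[
\|f\|_{L^6(\R^3)}\le C\prod_{j=1}^3\|\partial_jf\|_{L^2(\R^3)}^{1/3}.
\]
By even reflection, the same holds on a half space. Cover $\overline{\Omega_\rho}$ by finitely many normal coordinate patches contained in $B_{2\rho}$, and apply this inequality to $u$ times a partition of unity. In each patch $Y=\partial_s$. Hence one factor is $O(n^{1/3})$, and the other two are bounded in terms of the energy.

{\bf (ii)} First let $v$ be a strong solution of $v_{tt}-\Delta v=F$, $\partial_\nu v=0$. Then $Yv=-\partial_\nu v=0$ on $\Gamma$. So $Yv\in C(H_0^1)\cap C^1(L^2)\cap C^2(H^{-1})$ solves the Dirichlet problem
\[
(Yv)_{tt}+\mathcal LYv=YF+[Y,\Delta]v+Yv .
\]
The operators $Y:L^2\to H^{-1}$, $Y:\dot H^1\to L^2$ and $[Y,\Delta]:\dot H^1\to H^{-1}$ are bounded. By approximation of the data and the source, $(z,z_t)$ is therefore the mild solution in $L^2\times H^{-1}$ of
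\begin{equation}\label{zeq}
z_{tt}+\mathcal Lz=-Y(u^5)+\Xi,\qquad\Xi=[Y,\Delta]u+Yu,\qquad\|\Xi(t)\|_{-1}\lesssim1 .
\end{equation}
For almost every $t$ we have $Y(u^5)=5u^4z$. Since $L^{6/5}\subset H^{-1}$, it follows that $\|Y(u^5)\|_{-1}\lesssim\|u\|_{12}^4\|z\|_2$. The homogeneous flow of \eqref{zeq} is isometric on $L^2\times H^{-1}$, and $\|u(t)\|_{L^2(\Omega_{2\rho})}$ is Lipschitz in $t$. Hence
\[
n(t_2)\le n(t_1)+C\int_{t_1}^{t_2}\big(1+\|u\|_{12}^4\,n\big)\,dt,
\]
and Gronwall's inequality gives (ii).

{\bf (iii)} Theorem \ref{thlot} and Proposition \ref{mor}, with $R=3\rho$, give
\begin{equation}\label{zav}
\int_0^T\big(\|z\|_2^2+\|u\|^2_{L^2(\Omega_{2\rho})}\big)dt=o(T).
\end{equation}
To recover $z_t$, pair \eqref{zeq} with $\psi=\mathcal L^{-1}z$:
\[
\frac d{dt}(z_t,\psi)=\|z_t\|_{-1}^2-\|z\|_2^2+(\Xi,\psi)+\int_\Omega u^5\dv(\kappa\psi\nabla d)\,dx .
\]
We have $\|\psi\|_{W^{1,6}}\lesssim\|\psi\|_{H^2}\lesssim\|z\|_2$ and $\|u^5\|_{6/5}\lesssim1$. So the last two terms are $O(\|z\|_2)$. Since $\|z\|_2$ and $(z_t,\psi)$ are bounded,
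\[
\int_0^T\|z_t\|_{-1}^2dt\lesssim1+\int_0^T\|z\|_2\,dt .
\]
The right side is $o(T)$ by \eqref{zav} and the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Proof of Theorem \ref{thloc}}

We claim that there is $\delta\in(0,1)$ such that
\begin{equation}\label{claim}
t_1\ge t_*,\quad n(t_1)\le\delta\qquad\Longrightarrow\qquad\|u(t)\|_6\le\varepsilon_0\ \text{ for }t\in[t_1,t_1+\delta].
\end{equation}
By \eqref{outer} and Proposition \ref{two}(i), $\|u(t)\|_6\le\varepsilon_0/4+Cn(t)^{1/3}$ for $t\ge t_*$. In particular, $\|u(t_1)\|_6\le\varepsilon_0/2$ if $\delta$ is small. Suppose that $\|u\|_6\le\varepsilon_0$ on $[t_1,t]$, where $t\le t_1+\delta$. Lemma \ref{small} and Proposition \ref{two}(ii) give $n(t)\le C\delta$, with $C$ independent of $t_1$ and $\delta$. For small $\delta$ this improves the bound to $\|u(t)\|_6\le\varepsilon_0/2$. The claim follows by continuity.

Fix $T_0\ge1$. Call the interval $I_k=[kT_0,(k+1)T_0]$ \emph{good} if $\|u\|_6\le\varepsilon_0$ on it, and \emph{bad} otherwise. Let $I_k$ be bad with $kT_0\ge t_*+1$, and take $t\in I_k$ with $\|u(t)\|_6>\varepsilon_0$. By \eqref{claim}, $n>\delta$ throughout $[t-\delta,t]$. Therefore
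\[
\int_{kT_0-1}^{(k+1)T_0}n^2\,dt\ge\delta^3 .
\]
These intervals have bounded overlap. By Proposition \ref{two}(iii), only $o(j)$ of the first $j$ intervals are bad. On a bad interval $\int_{I_k}E_R[u]\,dt\lesssim_RT_0$. On a good interval this integral is at most $C_R$, independently of $T_0$, by Lemma \ref{small}. Consequently,
\[
\limsup_{T\to\infty}\frac1T\int_0^TE_R[u]\,dt\le\frac{C_R}{T_0}.
\]
Letting $T_0\to\infty$ finishes the proof. \qed

\section{Proof of Theorem \ref{thsc} -- Scattering}

We return to the notation of Section \ref{secfar}. Let $\varepsilon>0$, and choose $L\ge2R_0$ so that the initial energy in $\{|x|>L\}$ is at most $\varepsilon$. The energy in $\{|x|>t+L\}$ is nonincreasing for $t\ge0$, because its flux through the cone is nonnegative. So \eqref{en} gives
\begin{equation}\label{cone}
\int_{t+L}^\infty e\,dr\le\varepsilon,\qquad t\ge0 .
\end{equation}
Put $f(t,r)=\zeta(r)\min\{r,t+L\}$ and $\mathcal M(t)=\int f(\alpha-\beta)\,dr$. Subtracting \eqref{out} from \eqref{in}, we obtain
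\[
\mathcal M'(t)=\int\Big[f_t(\alpha-\beta)-f_r(\alpha+\beta-2q)-\frac fr(4q_1+8q_2)\Big]dr .
\]
For $2R_0<r<t+L$, the bracket equals $-(\alpha+\beta+2q_1+6q_2)$, which is at most $-e$. For $r>t+L$, it is at most $e$. The region $r<2R_0$ contributes $O(E_{2R_0}[u])$; here we use $\int_{\Omega_{2R_0}}u^6dx\lesssim E_{2R_0}[u]$. By \eqref{en} and the trace theorem, we also have $\int_{2R_0}^\infty e\,dr\ge E-CE_{2R_0}[u]$. Together with \eqref{cone}, these bounds give
\[
\mathcal M'(t)\le-E+2\varepsilon+CE_{2R_0}[u](t).
\]
Integrate and apply Theorem \ref{thloc}. As $T\to\infty$,
\[
(E-2\varepsilon)T-o(T)\le-\mathcal M(T)\le(T+L)\int_{R_0}^\infty(\alpha+\beta)\,dr\le(T+L)\Big(E-\frac16\|u(T)\|_6^6\Big).
\]
Thus $\limsup_{T\to\infty}\|u(T)\|_6^6\le12\varepsilon$. Since $\varepsilon$ is arbitrary, $\|u(t)\|_6\to0$ as $t\to+\infty$. By time reversal, the same holds as $t\to-\infty$.

Lemma \ref{small} now applies on neighborhoods of $\pm\infty$. On the remaining compact interval we use (A) and \eqref{lin}. It follows that $u\in L^4(\R;L^{12})$ and $u^5\in L^1(\R;L^2)$, the latter meaning that $u\in L^5(\R;L^{10})$. Hence
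\[
\Phi_\pm=\Phi(0)-\int_0^{\pm\infty}S(-s)\big(0,u(s)^5\big)\,ds
\]
are well defined in $\HH$. By Duhamel's formula,
\[
\|\Phi(t)-S(t)\Phi_\pm\|_\HH\le\Big|\int_t^{\pm\infty}\|u(s)^5\|_2\,ds\Big|\longrightarrow0\qquad\text{as }t\to\pm\infty .
\]
The states $\Phi_\pm$ are unique because $S(t)$ is an isometry. \qed

\begin{thebibliography}{99}\small
\bibitem{AS} F. Abou Shakra, Asymptotics of the critical non-linear wave equation for a class of non star-shaped obstacles, arXiv:1206.0272.
\bibitem{Al} F. J. Almgren, Dirichlet's problem for multiple valued functions and the regularity of mass minimizing integral currents, in \emph{Minimal Submanifolds and Geodesics}, North-Holland, 1979.
\bibitem{BG} H. Bahouri and P. G\'erard, High frequency approximation of solutions to critical nonlinear wave equations, \emph{Amer. J. Math.} 121 (1999), 131--175.
\bibitem{BS} H. Bahouri and J. Shatah, Decay estimates for the critical semilinear wave equation, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 15 (1998), 783--789.
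\bibitem{BSS} M. D. Blair, H. F. Smith and C. D. Sogge, Strichartz estimates for the wave equation on manifolds with boundary, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 26 (2009), 1817--1829.
\bibitem{BL} M. Bongarti and I. Lasiecka, Boundary feedback stabilization of a critical nonlinear JMGT equation with Neumann-undissipated part of the boundary, arXiv preprint, December 2021.
\bibitem{Bu} N. Burq, Global Strichartz estimates for nontrapping geometries: about an article by H. Smith and C. Sogge, \emph{Comm. Partial Differential Equations} 28 (2003), 1675--1683.
\bibitem{BLP} N. Burq, G. Lebeau and F. Planchon, Global existence for energy critical waves in 3-D domains, \emph{J. Amer. Math. Soc.} 21 (2008), 831--845.
\bibitem{BP} N. Burq and F. Planchon, Global existence for energy critical waves in 3-D domains: Neumann boundary conditions, \emph{Amer. J. Math.} 131 (2009), 1715--1742.
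\bibitem{DR} M. Dafermos and I. Rodnianski, A new physical-space approach to decay for the wave equation with applications to black hole spacetimes, in \emph{XVIth International Congress on Mathematical Physics}, World Scientific, 2010.
\bibitem{DL} T. Duyckaerts and D. Lafontaine, Scattering for critical radial Neumann waves outside a ball, \emph{Rev. Mat. Iberoam.} 38 (2022), 659--703.
\bibitem{GL} N. Garofalo and F.-H. Lin, Monotonicity properties of variational integrals, $A_p$ weights and unique continuation, \emph{Indiana Univ. Math. J.} 35 (1986), 245--268.
\bibitem{G} M. G. Grillakis, Regularity and asymptotic behaviour of the wave equation with a critical nonlinearity, \emph{Ann. of Math.} 132 (1990), 485--509.
\bibitem{HMSSZ} K. Hidano, J. Metcalfe, H. F. Smith, C. D. Sogge and Y. Zhou, On abstract Strichartz estimates and the Strauss conjecture for nontrapping obstacles, \emph{Trans. Amer. Math. Soc.} 362 (2010), 2789--2809.
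\bibitem{K} T. Kato, Growth properties of solutions of the reduced wave equation with a variable coefficient, \emph{Comm. Pure Appl. Math.} 12 (1959), 403--425.
\bibitem{La} D. Lafontaine, About the wave equation outside two strictly convex obstacles, \emph{Comm. Partial Differential Equations}, doi:10.1080/03605302.2021.2008964.
\bibitem{LL} D. Lafontaine and C. Laurent, On scattering and profile decomposition for critical nonlinear waves outside weakly trapping obstacles, arXiv:2604.15947.
\bibitem{LTZ} I. Lasiecka, R. Triggiani and X. Zhang, Nonconservative wave equations with unobserved Neumann B.C.: global uniqueness and observability in one shot, \emph{Contemp. Math.} 268 (2000), 227--325.
\bibitem{M} C. S. Morawetz, Time decay for the nonlinear Klein--Gordon equation, \emph{Proc. Roy. Soc. London Ser. A} 306 (1968), 291--296.
\bibitem{SS} J. Shatah and M. Struwe, Well-posedness in the energy space for semilinear wave equations with critical growth, \emph{Internat. Math. Res. Notices} (1994), 303--309.
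\bibitem{Sh} R. Shen, Inward/outward energy theory of non-radial solutions to 3D semi-linear wave equation, arXiv:1910.09805.
\bibitem{SmS} H. F. Smith and C. D. Sogge, Global Strichartz estimates for nontrapping perturbations of the Laplacian, \emph{Comm. Partial Differential Equations} 25 (2000), 2171--2183.
\bibitem{T} T. Tao, Spacetime bounds for the energy-critical nonlinear wave equation in three spatial dimensions, \emph{Dyn. Partial Differ. Equ.} 3 (2006), 93--110.
\end{thebibliography}
\end{document}
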